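\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cN}{\mathcal{N}}
\allowdisplaybreaks

\title[Exact Weyl multipliers for series of dilated functions]{Exact Weyl multipliers for series of dilated functions and the growth of GCD matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1/2<\alpha<1$. We find all non-decreasing Weyl multipliers for the series $\sum c_kf(kx)$, where $f$ ranges over the functions with Fourier coefficients $O(j^{-\alpha})$. For $L^2$ convergence and for almost everywhere convergence alike, the smallest one is the largest eigenvalue of the $k\times k$ GCD matrix. We prove the analogous result for $\sum c_kf(n_kx)$ with increasing $(n_k)$, and we evaluate the relevant eigenvalues up to bounded factors. This gives the sharp constants in two theorems of Aistleitner, Berkes, Seip and Weber, and settles their question on almost everywhere convergence.
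\end{abstract}

\maketitle

\section{Introduction}

By Carleson's theorem \cite{carleson}, a trigonometric series with square summable coefficients converges almost everywhere as well as in $L^2$. Both conclusions can fail when the sine is replaced by another periodic function $f$. One then asks for which weights $w$ the condition
\begin{equation}\label{weyl}
\sum_{k=1}^\infty c_k^2\,w(k)<\infty
\end{equation}
on the real coefficients $c_k$ guarantees the convergence of
\begin{equation}\label{fkx}
\sum_{k=1}^\infty c_kf(kx),
\end{equation}
or of
\begin{equation}\label{fnkx}
\sum_{k=1}^\infty c_kf(n_kx),
\end{equation}
where the $n_k$ are distinct positive integers. Such weights are called Weyl multipliers.

We fix $\alpha\in(1/2,1)$ and consider the class $C_\alpha$ of real $1$-periodic functions in $L^2(0,1)$ with mean zero and $\hat f(j)=O(|j|^{-\alpha})$. Improving on Br\'emont \cite{bremont}, Aistleitner, Berkes, Seip and Weber \cite{absw} showed that the weights
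\begin{equation}\label{old}
\exp\left(\frac{K(\log k)^{1-\alpha}}{\log\log k}\right)\qquad\text{and}\qquad \exp\left(\frac{K(\log k)^{1-\alpha}}{(\log\log k)^\alpha}\right)
\end{equation}
suffice for \eqref{fkx} and \eqref{fnkx} respectively, in both senses of convergence, when $K$ is large enough. In neither case was the critical value of $K$ found. For \eqref{fkx}, they showed that $K=3/(1-\alpha)+4/\sqrt{2\alpha-1}$ is sufficient, and that $L^2$ convergence can fail if $K<1/(1-\alpha)$. They left open whether a weight of this size is needed for the almost everywhere convergence of \eqref{fkx}; their lower bound for that problem has $\log k$ in place of $k$ in the second weight of \eqref{old}.

We answer these questions by giving conditions on $w$ that are both necessary and sufficient. The results are stated in Section~\ref{results}. Section~\ref{background} describes the method and its sources, Section~\ref{aux} contains the lemmas, and Section~\ref{proofs} the proofs of the theorems.

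\section{Results}\label{results}

Implied constants, and constants called $K$ in the proofs, depend at most on $\alpha$, $f$ and $w$. We write $\|\cdot\|$ for the norm of $L^2(0,1)$ and $\|\cdot\|_2$ for that of $\ell^2$. For a finite set $\cN\subset\N$, let $\Lambda(\cN)$ be the largest eigenvalue of the GCD matrix
$$
\left(\frac{\gcd(m,n)^{2\alpha}}{(mn)^\alpha}\right)_{m,n\in\cN},
$$
and put
$$
\Lambda_N=\Lambda(\{1,\dots,N\}),\qquad \Lambda_N^*=\sup_{\#\cN\le N}\Lambda(\cN).
$$

\begin{theorem}\label{th1}
For a positive non-decreasing sequence $w$, the following are equivalent.
\begin{itemize}
\item[(a)] $w(k)\gg\Lambda_k$.
\item[(b)] Condition \eqref{weyl} implies that \eqref{fkx} converges in $L^2$ for all $f\in C_\alpha$.
\item[(c)] Condition \eqref{weyl} implies that \eqref{fkx} converges almost everywhere for all $f\in C_\alpha$.
\end{itemize}
If {\rm(a)} fails, there are $f\in C_\alpha$ and $(c_k)$ satisfying \eqref{weyl} for which \eqref{fkx} diverges both in $L^2$ and almost everywhere. Moreover, for every $f\in C_\alpha$,
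\begin{equation}\label{max1}
\Big\|\sup_M\Big|\sum_{k\le M}c_kf(kx)\Big|\Big\|^2\ll\sum_kc_k^2\Lambda_k.
\end{equation}
\end{theorem}

\begin{theorem}\label{th2}
For a positive non-decreasing sequence $w$, the following are equivalent.
\begin{itemize}
\item[(a)] $w(k)\gg\Lambda_k^*$.
\item[(b)] Condition \eqref{weyl} implies that \eqref{fnkx} converges in $L^2$ for all $f\in C_\alpha$ and all sequences $(n_k)$ of distinct positive integers.
\item[(c)] Condition \eqref{weyl} implies that \eqref{fnkx} converges almost everywhere for all $f\in C_\alpha$ and all increasing sequences $(n_k)$.
\end{itemize}
If {\rm(a)} fails, there are $f\in C_\alpha$, an increasing $(n_k)$, and $(c_k)$ satisfying \eqref{weyl} for which \eqref{fnkx} diverges both in $L^2$ and almost everywhere. For $f\in C_\alpha$ and increasing $(n_k)$ we have
\begin{equation}\label{max2}
\Big\|\sup_M\Big|\sum_{k\le M}c_kf(n_kx)\Big|\Big\|^2\ll\sum_kc_k^2\Lambda_k^*.
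\end{equation}
For distinct $n_k$ in any order, \eqref{fnkx} converges almost everywhere if $\sum c_k^2\Lambda_k^*(\log k)^2<\infty$.
\end{theorem}

To make these criteria explicit we need the size of the eigenvalues. Let $\mathcal G$ be the set of finitely supported sequences $g=(g_v)_{v\ge0}$ with $g_v\ge0$ and $\|g\|_2=1$. Put $A(g)=2\sum g_vg_{v+1}$ and, for $t\ge0$,
$$
E(t)=\sup_{g\in\mathcal G}\Big(tA(g)-\sum_v vg_v^2\Big),\qquad
E^*(t)=\sup_{g\in\mathcal G}\Big(tA(g)-\sum_v g_v^2\log g_v^{-2}\Big).
$$
We shall see that $E(j_{\nu,1}/2)=\nu+1$ for $\nu>-1$, where $j_{\nu,1}$ is the first positive zero of the Bessel function $J_\nu$. For $L>0$ define, with sums over the primes,
\begin{align*}
\Psi(L)&=\min_{\lambda>0}\ \lambda\Big(L+\sum_p(\log p)\,E\Big(\frac{p^{-\alpha}}{\lambda\log p}\Big)\Big),\\
\Psi^*(L)&=\min_{\lambda>0}\ \lambda\Big(L+\sum_pE^*\Big(\frac{p^{-\alpha}}{\lambda}\Big)\Big).
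\end{align*}

\begin{theorem}\label{th3}
For $N\ge2$ we have $\Lambda_N\asymp\exp\Psi(\log N)$ and $\Lambda_N^*\asymp\exp\Psi^*(\log N)$. As $N\to\infty$,
$$
\log\Lambda_N\sim\kappa\,\frac{(\log N)^{1-\alpha}}{\log\log N},\qquad
\log\Lambda_N^*\sim\kappa^*\frac{(\log N)^{1-\alpha}}{(\log\log N)^\alpha},
$$
where
\begin{align*}
\kappa&=\frac1{\alpha^\alpha(1-\alpha)^{1-\alpha}}\left(\int_{-1}^\infty\Big(\frac2{j_{\nu,1}}\Big)^{1/\alpha}d\nu\right)^\alpha,\\
\kappa^*&=\frac1{\alpha^\alpha(1-\alpha)^{1-\alpha}}\left(\int_0^\infty E^*(u^{-\alpha})\,du\right)^\alpha.
\end{align*}
\end{theorem}

The three theorems immediately give the critical constants in \cite[Theorems 1 and 2]{absw}.

\begin{corollary}
If $K>\kappa$, the first weight in \eqref{old} is a Weyl multiplier for \eqref{fkx} in the class $C_\alpha$, both for $L^2$ and for almost everywhere convergence. If $K<\kappa$, it is a Weyl multiplier in neither sense. The same holds for the second weight, the constant $\kappa^*$, and the series \eqref{fnkx} with arbitrary distinct $n_k$.
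\end{corollary}

Since $j_{\nu,1}\sim\nu$ as $\nu\to\infty$ and $j_{\nu,1}\sim2\sqrt{\nu+1}$ as $\nu\to-1$, we have $\kappa\sim2/(1-\alpha)$ as $\alpha\to1$ and $\kappa\sim2/\sqrt{2\alpha-1}$ as $\alpha\to1/2$.

The order of magnitude of $\log\Lambda_N$ is due to Hilberdink \cite{hilber}. That of $\log\Lambda_N^*$ is due to Aistleitner, Berkes and Seip \cite{abs}, with a second proof by Lewko and Radziwi\l\l\ \cite{lr}. Theorem~\ref{th3} also applies to the extremal GCD sum
$$
\Gamma_\alpha(N)=\sup_{\#\cN=N}\frac1N\sum_{m,n\in\cN}\frac{\gcd(m,n)^{2\alpha}}{(mn)^\alpha}.
$$
Indeed, $\Gamma_\alpha(N)\le\Lambda_N^*\ll(\log N)\max_{n\le N}\Gamma_\alpha(n)$ by \cite[Theorem 5]{abs}, and taking disjoint dilates of a set shows that $\Gamma_\alpha(n)\le2\Gamma_\alpha(N)$ for $n\le N$. Hence
$$
\log\Gamma_\alpha(N)\sim\kappa^*(\log N)^{1-\alpha}(\log\log N)^{-\alpha}.
$$
Sharp constants for this problem were known at the two endpoints: for $\alpha=1$ from \cite{lr}, and for $\alpha=1/2$ from the work of de la Bret\`eche and Tenenbaum \cite{bt}, which followed that of Bondarenko and Seip \cite{bs}. Dong and Wei \cite{dw} gave a lower bound as $\alpha\to1/2$. For $\alpha=1$, a sharp maximal inequality related to \eqref{max2} is \cite[Theorem 5]{lr}.

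Our results have two limitations. When $(n_k)$ is not increasing, Theorem~\ref{th2} determines the multiplier for almost everywhere convergence only up to the factor $(\log k)^2$. Also, we treat only monotone weights. Weights that depend on the factorization of $k$, as in \cite[Theorem 3]{absw} and \cite{weber}, pose a different problem.

\section{GCD matrices and the polytorus}\label{background}

For finitely supported real sequences $a,b$ on $\N$ and $\sigma>1/2$, let
$$
Q_\sigma(a,b)=\sum_{m,n}a_mb_n\frac{\gcd(m,n)^{2\sigma}}{(mn)^\sigma},\qquad Q=Q_\alpha.
$$
The link with dilated functions is the classical identity (cf.\ \cite[Lemma 1]{absw})
\begin{equation}\label{gram}
\sum_n\Big(\sum_{mj=n}a_mj^{-\sigma}\Big)\Big(\sum_{mj=n}b_mj^{-\sigma}\Big)=\zeta(2\sigma)Q_\sigma(a,b).
\end{equation}

Following \cite{abs}, we write $Q_\sigma$ as a Poisson integral. Take a variable $z_p$ on the unit circle for each prime in a finite set containing all prime factors of the integers under consideration. No constant will depend on this set. Integrals without a stated domain are taken with respect to normalized Haar measure on the resulting torus. Let $v_p(n)$ be the exponent of $p$ in $n$, and put
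$$
D_a(z)=\sum_na_n\prod_pz_p^{v_p(n)},\qquad X_\rho(z)=2\operatorname{Re}\sum_p\rho_pz_p
$$
for a complex sequence $\rho=(\rho_p)$. Then
\begin{equation}\label{poisson}
Q_\sigma(a,b)=\int D_a\overline{D_b}\,P_\sigma,\qquad
P_\sigma=\prod_p\frac{1-p^{-2\sigma}}{|1-p^{-\sigma}z_p|^2}\asymp\exp X_{(p^{-\sigma})}.
\end{equation}
The last estimate follows by taking logarithms, and is uniform in $z$ and in $\sigma\ge(1+2\alpha)/4$.

We treat the two series together, using the following notation.
\begin{itemize}
\item In the \emph{first case}, $n_k=k$, $\ell(x)=\log x$ and $\omega_g(v)=v$. A set is \emph{$L$-admissible} if it lies in $[1,e^L]$.
\item In the \emph{second case}, $\ell(x)=1$ and $\omega_g(v)=\log g_v^{-2}$. A set is \emph{$L$-admissible} if it has at most $e^L$ elements. In this case we drop the asterisks from $\Lambda^*,E^*,\Psi^*,\kappa^*$.
\end{itemize}
A sequence is $L$-admissible if its support is. Let $H(g)=\sum\omega_g(v)g_v^2$, summed over the support of $g$, and
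$$
\Omega_\lambda(\rho)=\sum_p\lambda\ell(p)\,E\Big(\frac{|\rho_p|}{\lambda\ell(p)}\Big),\qquad \Omega(\lambda)=\Omega_\lambda\big((p^{-\alpha})\big).
$$
In both cases $E(t)=\sup_g(tA(g)-H(g))$ and $\Psi(L)=\min_\lambda(\lambda L+\Omega(\lambda))$.

To bound $\Lambda_N$ we replace admissibility by a norm that factors over the primes. In the first case this is Rankin's trick, and the weighted matrix belongs to the family whose tensor product structure was studied by Hilberdink and Pushnitski \cite{hp}. In the second case we use an $\ell^q$ norm with $q$ close to $2$. Its tensorization and its relation to entropy are familiar from hypercontractivity \cite{beckner,gross}. The resulting bound loses only a constant factor, essentially because $\sum p^{-2\alpha}$ converges.

As in \cite{abs,lr}, the maximal inequalities come from splitting $f$ and combining the Carleson--Hunt theorem with a dyadic argument. We split $f$ according to the size of the frequency. Roughly speaking, only frequencies $j$ with $\log j$ in one window of width $W=\Psi^{1/2}\log\Psi$ matter (Lemma~\ref{window}). At scales of $\log n_k$ above $W$, partial sums of \eqref{fnkx} therefore behave like partial sums of a Fourier series. At scales below $W$, the GCD form gains a power of the ratio of the scales (Lemma~\ref{short}). The two regimes meet at the same scale, so no logarithm is lost.

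For divergence, we twist $f$ and the coefficients by a random multiplicative function. The fourth moment computation behind this is familiar from the study of polynomials with random multiplicative coefficients; see Benatar, Nishry and Rodgers \cite{bnr}.

Besides the prime number theorem and elementary probability, we use the following results.
\begin{itemize}
\item \emph{Carleson--Hunt} \cite{carleson,hunt}: the symmetric Fourier partial sums of $F\in L^2$ satisfy $\|\sup_n|S_nF|\|\ll\|F\|$.
\item \emph{Rademacher--Menshov}: suppose that $\|\sum_{k\in B}u_k\|^2\le\sum_{k\in B}\beta_k$ for all finite intervals $B\subset\N$, where $\beta_k\geq 0$. Then
$$
\Big\|\max_{M\le N}\Big|\sum_{k\le M}u_k\Big|\Big\|^2\ll(\log2N)^2\sum_{k\le N}\beta_k,
$$
and $\sum u_k$ converges almost everywhere if $\sum\beta_k(\log k)^2<\infty$.
\item \emph{Brun--Titchmarsh} \cite{mv}: an interval of length $T\ge2$ contains $O(T/\log T)$ primes.
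\item \emph{Erd\H os--Littlewood--Offord} \cite{erdos}: if $x_1,\dots,x_T\ge x>0$, then $\sum\pm x_i$, with independent fair signs, lies in a given interval of length $x$ with probability $O(T^{-1/2})$.
\item \emph{Bessel zeros} \cite[Chapter XV]{watson}: as $\nu$ runs through $(-1,\infty)$, the zero $j_{\nu,1}$ increases continuously and strictly from $0$ to $\infty$.
\end{itemize}

\section{Auxiliary results}\label{aux}

\begin{lemma}\label{E}
The function $E$ is convex and non-decreasing, $E(0)=0$, and $0<E(t)\le\min(2t,4t^2)$ for $t>0$. In the first case, $E(j_{\nu,1}/2)=\nu+1$ for $\nu>-1$.
\end{lemma}

\begin{proof}
The function $E$ is a supremum of non-decreasing affine functions, and $E(t)\le2t$ since $A\le2$ and $H\ge0$. Given $g$, let $v_0=0$ in the first case, and let $g_{v_0}$ be a largest entry in the second. With $\ve=1-g_{v_0}^2$ we have $H(g)\ge\ve$ and $A(g)\le4\sqrt\ve$. Hence $E(t)\le4t^2$. Testing with $g=(\sqrt{1-\ve},\sqrt\ve,0,\dots)$ for small $\ve\geq0$ gives $E(0)=0$ and $E(t)>0$.

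In the first case, let $2t=j_{\nu,1}$ and $u_v=J_{\nu+1+v}(2t)$. Then $u_{-1}=0$, $u_v>0$ for $v\ge0$, and
$$
t(u_{v-1}+u_{v+1})=(\nu+1+v)u_v.
$$
Summing the inequalities $2g_vg_{v+1}\le g_v^2u_{v+1}/u_v+g_{v+1}^2u_v/u_{v+1}$ gives $tA(g)\le\nu+1+H(g)$. Equality is approached by normalized truncations of the rapidly decreasing sequence $u$.
\end{proof}

Let $I=\int_0^\infty E(u^{-\alpha})\,du$. This is finite by Lemma~\ref{E}. In the first case the set where the integrand exceeds $\nu+1$ has measure $(2/j_{\nu,1})^{1/\alpha}$. Thus in both cases
$$
\kappa=I^\alpha\alpha^{-\alpha}(1-\alpha)^{\alpha-1}.
$$

For each $L$ choose a minimizer $\lambda=\lambda(L)$ in the definition of $\Psi(L)$, and define $y=y(L)$ by $\lambda\ell(y)=y^{-\alpha}$. Put
$$
h_p=\lambda\ell(p),\qquad t_p=p^{-\alpha}/h_p.
$$
Since $h_p\ge y^{-\alpha}$ for $p\ge y$, we have
\begin{equation}\label{ht}
h_p\min(t_p,t_p^2)\le\min(p^{-\alpha},y^\alpha p^{-2\alpha}).
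\end{equation}
Comparing minimizers shows that $\lambda(L)$ is non-increasing, and that $\Psi$ is concave and increasing, with
\begin{equation}\label{slow}
\Psi(L)\le\Psi(L')+\lambda(L')(L-L').
\end{equation}

\begin{lemma}\label{size}
Let $Y=L\log L/\ell(L)$. As $L\to\infty$ we have $y\asymp Y$ and $\Psi(L)\sim\kappa Y^{1-\alpha}/\log Y$. In particular, with $\Psi=\Psi(L)$,
$$
\lambda L\asymp\Psi,\qquad y^{1-\alpha}\asymp\Psi\log\Psi,\qquad\log y\asymp\log L\asymp\log\Psi.
$$
\end{lemma}

\begin{proof}
For the moment let $y\to\infty$ be a free parameter, with $\lambda=y^{-\alpha}/\ell(y)$. For $\ve y\le p\le y/\ve$ we have $h_p\sim y^{-\alpha}$ and $t_p\sim(p/y)^{-\alpha}$. By \eqref{ht}, the other primes contribute $O((\ve^{1-\alpha}+\ve^{2\alpha-1})y^{1-\alpha}/\log y)$ to $\Omega(\lambda)$. The prime number theorem now gives $\Omega(\lambda)\sim Iy^{1-\alpha}/\log y$. Hence, for $y=uY$ and locally uniformly in $u>0$,
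$$
\lambda L+\Omega(\lambda)\sim(u^{-\alpha}+Iu^{1-\alpha})\frac{Y^{1-\alpha}}{\log Y}.
$$
The first term on the left increases with $\lambda$ and the second decreases. So at a minimizer, $u$ stays bounded away from $0$ and $\infty$. Finally, the minimum of $u^{-\alpha}+Iu^{1-\alpha}$ is $\kappa$.
\end{proof}

\begin{lemma}\label{tensor}
Let $\lambda>0$ be arbitrary, let $a$ be $L$-admissible, and let $\sum|\rho_p|^2\ll1$. Then
$$
\int|D_a|^2e^{X_\rho}\ll\exp\big(\lambda L+\Omega_\lambda(\rho)\big)\|a\|_2^2.
$$
Consequently, for $L$-admissible $a$ and any finitely supported $b$,
\begin{equation}\label{bilinear}
|Q(a,b)|\ll e^{\Psi(L)}\|a\|_2\|b\|_2.
\end{equation}
\end{lemma}

\begin{proof}
By rotating the variables we may assume $\rho_p\ge0$. Then $e^{X_\rho}$ has non-negative Fourier coefficients, so we may also assume $a\ge0$. For a prime $p$ and $h=\lambda\ell(p)$, put
$$
N_p(g)^2=\sum_vp^{\lambda v}g_v^2\qquad\text{or}\qquad N_p(g)^2=\Big(\sum_vg_v^q\Big)^{2/q},\quad q=\frac2{1+\lambda},
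$$
in the first and second case respectively. For $g\in\mathcal G$, Jensen's inequality gives $e^{hH(g)}\le N_p(g)^2$. Therefore
\begin{align*}
\int\Big|\sum_vg_vz_p^v\Big|^2e^{2\rho_p\operatorname{Re}z_p}&\le1+\rho_pA(g)+O(\rho_p^2)\\
&\le1+hE(\rho_p/h)+hH(g)+O(\rho_p^2)\le M_pN_p(g)^2,
\end{align*}
where $M_p=\exp(hE(\rho_p/h)+O(\rho_p^2))$. By homogeneity, the outer inequality holds for all finitely supported $g\ge0$.

Define $N(a)^2=\sum n^\lambda a_n^2$ or $N(a)^2=(\sum a_n^q)^{2/q}$ according to the case. We claim that the integral in the lemma is at most $N(a)^2\prod M_p$, and argue by induction on the number of variables. Write $D_a=\sum_vz_p^vD_{a^{(v)}}$, where $D_{a^{(v)}}$ does not involve $z_p$. By Cauchy--Schwarz and the induction hypothesis, the weighted inner product of $D_{a^{(u)}}$ and $D_{a^{(v)}}$ in the other variables is at most $N(a^{(u)})N(a^{(v)})\prod_{p'\ne p}M_{p'}$. The Fourier coefficients of $e^{2\rho_p\operatorname{Re}z_p}$ are non-negative, so we may apply the one-variable inequality to $g_v=N(a^{(v)})$. Since $N_p(g)=N(a)$, the claim follows.

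Admissibility gives $N(a)^2\le e^{\lambda L}\|a\|_2^2$, by H\"older's inequality in the second case. This proves the first assertion. Now take $\lambda=\lambda(L)$, and note that $\Omega_{2\lambda}(2\rho)=2\Omega_\lambda(\rho)$. The first assertion, with $2\lambda$ and $\rho_p=2p^{-\alpha}$, gives $\int|D_a|^2P_\alpha^2\ll e^{2\Psi(L)}\|a\|_2^2$. Then \eqref{bilinear} follows from \eqref{poisson} and Cauchy--Schwarz.
\end{proof}

In the next two lemmas $L$ is large, $\lambda=\lambda(L)$ and $\Psi=\Psi(L)$.

\begin{lemma}\label{window}
There is a non-decreasing function $d=d(L)\asymp\Psi\log\Psi$ with the following property. If $W\asymp\Psi^{1/2}\log\Psi$, $r\in\mathbb Z$, and $a\ge0$ is $L$-admissible, then
$$
\sum_n\bigg(\sum_{\substack{mj=n\\ rW\le\log j-d<(r+1)W}}a_mj^{-\alpha}\bigg)^2\ll e^{-2|r|}e^{\Psi}\|a\|_2^2.
$$
\end{lemma}

\begin{proof}
Derivatives of convex functions are taken from the right. Put
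$$
d=\frac12\sum_pp^{-\alpha}(\log p)E'(t_p),\qquad F(\theta)=\sum_ph_pE(t_pp^\theta).
$$
Each $t_p$ is non-decreasing in $L$, and hence so is $d$. By Lemma~\ref{E} and convexity, $0<E(t)/t\le E'(t)\ll\min(1,t)$. Thus $d\asymp y^{1-\alpha}\asymp\Psi\log\Psi$.

Let $\theta=1/W$. The main point is to prove that
\begin{equation}\label{second}
F(\theta)+F(-\theta)-2F(0)\ll1.
\end{equation}
We do this by averaging over the primes, which avoids any need for smoothness of $E$. The function $\phi(\tau)=E(e^\tau)$ is convex, and $0\le\phi'(\tau)\ll\min(e^\tau,e^{2\tau})$. Let $\tau_p=\log t_p$. Consider the primes in $(x,2x]$, where $x=1,2,4,\dots$ and $x\le\exp\sqrt W$, and put $\xi=\theta\log2x\le1$. Such a prime contributes at most
\begin{equation}\label{contr}
h_p\,\xi\,\big(\phi'(\tau_p+\xi)-\phi'(\tau_p-\xi)\big)=h_p\,\xi\int_{(\tau_p-\xi,\tau_p+\xi]}d\phi'
\end{equation}
to \eqref{second}. We have $|\tau_p-\tau_{p'}|\ge\alpha|\log(p/p')|$. Hence the primes in $(x,2x]$ for which the range of integration contains a given point lie in an interval of length $O(\xi x)$. By the Brun--Titchmarsh inequality, their number is $O((\xi x+x^{1/4})/\log2x)$. Within $(x,2x]$, the quantities $h_p$ and $t_p$ vary by bounded factors. So by \eqref{ht} and the bound for $\phi'$, the sum of \eqref{contr} over these primes is
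$$
\ll(\theta^2x\log2x+\theta x^{1/4})\min(x^{-\alpha},y^\alpha x^{-2\alpha}).
$$
Summing over $x$ gives $O(\theta^2y^{1-\alpha}\log y+\theta)$, which is $O(1)$ by Lemma~\ref{size}. The remaining primes contribute $\ll y^\alpha\sum_{p>\exp\sqrt W}p^{-2\alpha+2\theta}=o(1)$. This proves \eqref{second}.

By convexity, $E(tp^{\pm\theta})\ge E(t)\pm tE'(t)\theta\log p$. So both numbers $F(\pm\theta)-F(0)\mp2\theta d$ are non-negative, and by \eqref{second} both are $O(1)$. In the sum to be estimated, we have
$$
j^{-\alpha}\le j^{-\alpha+\theta}e^{-\theta d-r}\quad\text{if }r\ge0,\qquad
j^{-\alpha}\le j^{-\alpha-\theta}e^{\theta d+r+1}\quad\text{if }r<0.
$$
By \eqref{gram}, \eqref{poisson} and Lemma~\ref{tensor}, the sum is therefore
$$
\ll e^{-2|r|}\exp\big(\lambda L+F(\pm\theta)\mp2\theta d\big)\|a\|_2^2\ll e^{-2|r|}e^{\lambda L+F(0)}\|a\|_2^2.
$$
Since $\lambda L+F(0)=\Psi$, we are done.
\end{proof}

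\begin{lemma}\label{short}
Let $\delta>0$, let $a\ge0$ be $L$-admissible, and suppose that $|\log(m/n)|\le\delta$ for all $m,n$ in the support of $a$. Then
$$
Q(a,a)\ll\eta\,e^\Psi\|a\|_2^2,\qquad\text{where}\quad\eta^2=\Big(1+\frac\delta{\log\Psi}\Big)\Psi^{-1/2}.
$$
If $\delta\le\exp(-(\log L)^4)$, the same bound holds with $\eta=L^{-6}$.
\end{lemma}

\begin{proof}
Let $\tau,\tau'$ be independent centered Gaussian variables of variance $\delta^{-2}$. Write $X^\tau$ for $X_\rho$ with $\rho_p=p^{-\alpha-\ii\tau}$. The number $\E(m/n)^{\ii\tau}$ exceeds $1/2$ when $m,n$ lie in the support of $a$. Inserting this factor into $Q(a,a)$ and rotating the variables in \eqref{poisson}, we get $Q(a,a)\ll\int|D_a|^2\,\E e^{X^\tau}$. By Cauchy--Schwarz,
$$
Q(a,a)^2\ll\|a\|_2^2\ \E\int|D_a|^2e^{X^\tau+X^{\tau'}}.
$$
With $u=\tau-\tau'$, we have $X^\tau+X^{\tau'}=X_\rho$, where $|\rho_p|=2p^{-\alpha}|\cos(\frac u2\log p)|$. Convexity gives $E(st)\le sE(t)$ for $0\le s\le1$, and $1-|\cos x|\ge(1-\cos2x)/4$. Hence
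$$
\Omega_{2\lambda}(\rho)\le2\Omega(\lambda)-2\beta\sum_{y<p\le2y}(1-\cos(u\log p)),\qquad
\beta=\frac14\min_{y<p\le2y}h_pE(t_p)\asymp y^{-\alpha}.
$$
Apply Lemma~\ref{tensor} with $2\lambda$, and use $e^{-2x}\le1-x$ for $0\le x\le1/2$. This yields
$$
Q(a,a)^2\ll e^{2\Psi}\|a\|_2^4\ \E\prod_{y<p\le2y}\big(1-\beta+\beta\cos(u\log p)\big).
$$
The product is the characteristic function, at $u$, of $S=\sum_{y<p\le2y}\epsilon_p\log p$. Here the $\epsilon_p$ are independent, equal to $\pm1$ with probability $\beta/2$ each, and $0$ otherwise. So the last expectation equals
$$
\E e^{-S^2/\delta^2}\ll\sup_x\mathbb P(x\le S\le x+\delta).
$$
It remains to show that this supremum is $O(\eta^2)$.

The number $T$ of non-zero $\epsilon_p$ is binomial with mean $\mu\asymp y^{1-\alpha}/\log y\asymp\Psi$. Thus $T\ge\mu/2$ outside an event of probability at most $e^{-\mu/8}$, which is negligible. Condition on the set of $p$ with $\epsilon_p\ne0$, and assume $T\ge\mu/2$. The signs are then independent and fair, and the Erd\H os--Littlewood--Offord inequality gives the bound $O((1+\delta/\log y)\Psi^{-1/2})$.

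For the second assertion, condition further on all but $T_0=\lfloor20\log y\rfloor$ of the signs. Two different choices of the remaining signs give values of $S$ that differ by $2\log(m/n)$, with distinct integers $m,n\le(2y)^{T_0}$. The absolute value of this difference exceeds $(2y)^{-T_0}>\delta$. So the probability is at most $2^{-T_0}\ll y^{-13}\ll L^{-12}$.
\end{proof}

The last lemma converts large GCD forms into divergence, with no loss in the size of the coefficients or of the integers involved.

\begin{lemma}\label{diverge}
For $i\geq1$, let $a^{(i)}\ge0$ be supported on a finite set $\cN_i$, and suppose that $Q(a^{(i)},a^{(i)})\to\infty$. Let $q_i\to\infty$ be positive integers with $\max q_i\cN_i<\min q_{i+1}\cN_{i+1}$. Then there are $f\in C_\alpha$ and real numbers $b_n$, supported on $\bigcup q_i\cN_i$, such that $|b_{q_im}|\le2a^{(i)}_m$ for $m\in\cN_i$ and $\sum b_nf(nx)$ diverges both in $L^2$ and almost everywhere.
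\end{lemma}

\begin{proof}
Let $\chi$ be completely multiplicative, with the $\chi(p)$ independent and uniformly distributed on the unit circle. Put
$$
\varphi(x)=\sum_{j\ge1}\chi(j)j^{-\alpha}e^{2\pi\ii jx},\qquad Z_i(x)=\sum_ma_m^{(i)}\chi(m)\varphi(mx).
$$
The $n$th Fourier coefficient of $Z_i$ is $\chi(n)\sum_{mj=n}a^{(i)}_mj^{-\alpha}$. By \eqref{gram}, the number $\sigma_i^2=\|Z_i\|^2=\zeta(2\alpha)Q(a^{(i)},a^{(i)})$ does not depend on $\chi$, and it tends to infinity.

The equations $m_1m_2=m_3m_4$ and $m_1+m_2=m_3+m_4$ together force $\{m_1,m_2\}=\{m_3,m_4\}$. Expanding the Fourier partial sums and using Fatou's lemma, we obtain
$$
\E\int_0^1|Z_i|^4\,dx\le2\sigma_i^4.
$$
By the Paley--Zygmund inequality, the set of $x\in[0,1]$ with $|Z_i(x)|^2\ge\sigma_i^2/2$ has expected measure at least $1/8$. By Fatou's lemma again, we can fix $\chi$ such that this measure is at least $1/9$ for infinitely many $i$.

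The set $\mathcal E_i=\{x:|Z_i(q_ix)|^2\ge\sigma_i^2/2\}$ has period $1/q_i$, and $q_i\to\infty$. Hence $\limsup\mathcal E_i$ fills at least a ninth of every interval. By Lebesgue's density theorem it has full measure. Let $\gamma_{q_im}=a^{(i)}_m\chi(m)$ for $m\in\cN_i$, and let $\gamma_n=0$ for all other $n$. The complex series $\sum\gamma_n\varphi(nx)$ has the block sums $Z_i(q_ix)$. It therefore diverges in $L^2$ and almost everywhere.

To pass to real series, consider, for $(s,t)\in[0,1]^2$,
$$
b_n=\operatorname{Re}\gamma_n+s\operatorname{Im}\gamma_n,\qquad f=\operatorname{Re}\varphi+t\operatorname{Im}\varphi\in C_\alpha.
$$
Then $\sum b_nf(nx)$ is a combination of four fixed real series with coefficients $1,s,t,st$. At a point $x$ where the complex series diverges, one of the four diverges. Choose a linear functional on the space of real series that vanishes on convergent series but not on this one. It shows that $\sum b_nf(nx)$ can converge only if $(s,t)$ is a zero of a certain non-zero polynomial. By Fubini's theorem, almost every $(s,t)$ gives a series that diverges almost everywhere. The same argument applies to convergence in $L^2$.
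\end{proof}

\section{Proofs}\label{proofs}

We begin with Theorem~\ref{th3}, since it is used for the other two.

\begin{proof}[Proof of Theorem~\ref{th3}]
The bound $\Lambda_N\ll\exp\Psi(\log N)$ is contained in \eqref{bilinear}. In view of Lemma~\ref{size}, only the reverse inequality remains to be proved.

Let $L$ be large and $\lambda=\lambda(L)$. Consider families $(g_p)$ in $\mathcal G$ with $g_p=(1,0,0,\dots)$ for all but finitely many $p$, and put
$$
\mathbf A=\sum_pp^{-\alpha}A(g_p),\qquad\mathbf H=\sum_p\ell(p)H(g_p).
$$
For each $\mu>0$, the supremum of $\mathbf A-\mu\mathbf H$ is $\Omega(\mu)$. If $\mu\ge\lambda/2$, it is approached by families that satisfy
\begin{equation}\label{tame}
\lambda\ell(p)\Big(\sum_v\omega_{g_p}(v)^2g_{p,v}^2\Big)^{1/2}\le4p^{-\alpha}\qquad\text{for all }p.
\end{equation}
To see this, let $g$ maximize $tA(g)-H(g)$ among the members of $\mathcal G$ supported in $\{0,\dots,V\}$, and let $M\ge0$ be the maximum. Put $g_{-1}=0$. On the support of $g$, the Lagrange equations read
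$$
t(g_{v-1}+g_{v+1})=(\omega_g(v)+M)g_v
$$
in both cases. Hence $\|\omega_gg\|_2\le2t$. Now take $t=p^{-\alpha}/(\mu\ell(p))$ for each $p\le V$, and let $V\to\infty$.

Next we find a family satisfying \eqref{tame} with
\begin{equation}\label{family}
|\mathbf H-L|\le4/\lambda,\qquad\mathbf A\ge\Psi(L)-6.
\end{equation}
Call $\Omega(\lambda)-(\mathbf A-\lambda\mathbf H)$ the defect of a family. It is a sum of non-negative contributions from the individual primes. For small $\ve>0$, choose two families satisfying \eqref{tame} with
$$
\mathbf A^\pm-(\lambda\pm\ve)\mathbf H^\pm\ge\Omega(\lambda\pm\ve)-\ve^2.
$$
The minimizing property of $\lambda$ gives $\Omega(\lambda\pm\ve)\ge\Omega(\lambda)\mp\ve L$. So the two defects are at most $\pm\ve(L-\mathbf H^\pm)+\ve^2$. Since defects are non-negative, $\mathbf H^+\le L+\ve$ and $\mathbf H^-\ge L-\ve$. Comparison with $\mathbf A^--\frac\lambda2\mathbf H^-\le\Omega(\lambda/2)$ shows that $\mathbf H^-$ stays bounded as $\ve\to0$. Thus both defects are at most $1$ when $\ve$ is small.

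Pass from one family to the other by changing one prime at a time. Each intermediate family satisfies \eqref{tame} and has defect at most $2$. By \eqref{tame}, each step changes $\mathbf H$ by at most $4/\lambda$. So one of these families has $|\mathbf H-L|\le4/\lambda$, and then $\mathbf A\ge\Omega(\lambda)+\lambda\mathbf H-2\ge\Psi(L)-6$. This is \eqref{family}.

For this family put $a_n=\prod_pg_{p,v_p(n)}$. Under the probability distribution $(a_n^2)$, the exponents $v_p(n)$ are independent. The variable
$$
U(n)=\sum_p\ell(p)\,\omega_{g_p}(v_p(n))
$$
has mean $\mathbf H$, and by \eqref{tame} its variance is $O(\lambda^{-2}\sum p^{-2\alpha})=O(\lambda^{-2})$. Let $\tilde a$ be the restriction of $a$ to the set where $U(n)\le L+K/\lambda$. For a large constant $K$, Chebyshev's inequality gives $\|a-\tilde a\|_2\le1/4$. We have $U(n)=\log n$ in the first case and $U(n)=\log a_n^{-2}$ in the second. So in both cases $\tilde a$ is $(L+K/\lambda)$-admissible.

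On the torus, $|D_a|^2$ is the density of a product probability measure. Under this measure $X=X_{(p^{-\alpha})}$ has mean $\mathbf A$ and variance at most $4\sum p^{-2\alpha}$. For large $K$, the set $\mathcal S=\{X\ge\mathbf A-K\}$ therefore satisfies $\int_{\mathcal S}|D_a|^2\ge9/16$. By the triangle inequality, $\int_{\mathcal S}|D_{\tilde a}|^2\ge1/4$. Now \eqref{poisson} and \eqref{family} give
$$
Q(\tilde a,\tilde a)\gg e^{\mathbf A}\gg e^{\Psi(L)}\|\tilde a\|_2^2.
$$

Finally, let $L=\log N$, and apply this with $L'=L-K/\lambda(L)$ in place of $L$. By Lemma~\ref{size} we have $L'\sim L$ and $\lambda(L)\le\lambda(L')\ll\lambda(L)$. Hence the resulting sequence is $L$-admissible, and $\Psi(L')\ge\Psi(L)-O(1)$ by \eqref{slow}. Thus $\Lambda_N\gg e^{\Psi(L)}$.
\end{proof}

\begin{proof}[Proof of the convergence parts of Theorems~\ref{th1} and~\ref{th2}]
We may assume that $|\hat f(j)|\le|j|^{-\alpha}$. For a set $B$ of indices put
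$$
[B]=\Big(\sum_{k\in B}c_k^2\Lambda_k\Big)^{1/2}.
$$
It suffices to prove the norm and maximal inequalities for finitely supported $(c_k)$. A bounded number of initial terms can be handled by the triangle inequality, so we assume that $c_k=0$ for small $k$. For large integers $m$, define $L_m$ by $\Psi(L_m)=m$, and let
$$
\Delta_m=\{k:L_{m-1}<\log k\le L_m\}.
$$
The set $\{n_k:k\in\Delta_m\}$ is $L_m$-admissible, and by Theorem~\ref{th3} we have $\Lambda_k\asymp e^m$ for $k\in\Delta_m$.

\smallskip
\emph{Step 1: almost orthogonality.} Let each $f_k$ be obtained by deleting some terms, or none, from the Fourier series of $f$. Given $B$, put $u_m=\sum_{k\in B\cap\Delta_m}c_kf_k(n_kx)$. By \eqref{gram} and \eqref{bilinear}, applied to the absolute values of the coefficients and with $L=L_{\min(m,m')}$,
$$
|\langle u_m,u_{m'}\rangle|\ll e^{-|m-m'|/2}[B\cap\Delta_m][B\cap\Delta_{m'}].
$$
Suppose also that $\|u_m\|\ll\ve[B\cap\Delta_m]$ for all $m$. Taking the geometric mean of the two resulting bounds for the inner product, we can replace $e^{-|m-m'|/2}$ by $\ve e^{-|m-m'|/4}$. Summation over $m,m'$ gives
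\begin{equation}\label{glue}
\Big\|\sum_{k\in B}c_kf_k(n_kx)\Big\|\ll\ve^{1/2}[B].
\end{equation}
The choice $\ve=1$ is always permitted, whatever the order of the $n_k$. This proves that (a) implies (b) in both theorems. Together with the Rademacher--Menshov theorem, it also proves the last assertion of Theorem~\ref{th2}.

From now on $(n_k)$ is increasing. For a finite interval $B$ of indices, write
$$
\mathcal M_B(x)=\max_M\Big|\sum_{k\in B,\ k\le M}c_kf(n_kx)\Big|.
$$
For large $s$, put
$$
R_s=\bigcup_{2^s\le m<2^{s+1}}\Delta_m,\qquad W_s=s2^{s/2}.
$$
If $2^s\le m<2^{s+1}$, then Lemma~\ref{window} applies with $L=L_m$ and $W=W_s$. By Lemma~\ref{size}, we also have $L_m\asymp L_{2^{s+1}}$ and $\log L_m\asymp s$. For $k\in\Delta_m$ put $d_k=d(L_m)$. This sequence is non-decreasing, and $d_k\asymp s2^s$ on $R_s$. Divide $R_s$ into the blocks
$$
B_{s,i}=\{k\in R_s:iW_s\le\log n_k+d_k<(i+1)W_s\}.
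$$
These are consecutive intervals of indices, possibly empty. On each of them, $\log n_k$ stays in a half-open interval of length $W_s$.

\smallskip
\emph{Step 2: inside a block.} We show that $\|\mathcal M_B\|\ll[B]$ for $B=B_{s,i}$. Bisect the interval containing the numbers $\log n_k$ repeatedly. After $\nu$ bisections, this divides $B$ into $2^\nu$ pieces, which we call pieces of level $\nu$. By \eqref{gram}, Lemma~\ref{short} with $\delta=2^{-\nu}W_s$, and \eqref{glue} with $\ve=\eta^{1/2}$, each such piece $B'$ satisfies
$$
\Big\|\sum_{k\in B'}c_kf(n_kx)\Big\|\ll(2^{-\nu}+2^{-s/2})^{1/8}[B'].
$$
We stop at level $\nu=s^5$, where the second part of Lemma~\ref{short} applies. Put $L=L_{2^{s+1}}$. For every subset of a piece $B'$ of this last level, we get the same bound with the factor $L^{-3/2}$. Since $\#B'\le e^L$, the Rademacher--Menshov inequality gives $\|\mathcal M_{B'}\|\ll L^{-1/2}[B']$.

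An initial segment of $B$ is a disjoint union of at most one piece of each level and an initial segment of a piece of the last level. At each level, bound the maximum over the pieces by the square root of the sum of squares. We obtain
$$
\|\mathcal M_B\|\ll\Big(L^{-1/2}+\sum_{0\le\nu\le s^5}(2^{-\nu}+2^{-s/2})^{1/8}\Big)[B]\ll[B].
$$

\smallskip
\emph{Step 3: inside $R_s$.} For $k\in R_s$ and $r\in\mathbb Z$, let $f_{k,r}$ be the part of the Fourier series of $f$ with $rW_s\le\log|j|-d_k<(r+1)W_s$. Put
$$
U_{s,i,r}=\sum_{k\in B_{s,i}}c_kf_{k,r}(n_kx).
$$
By Lemma~\ref{window} and \eqref{glue} with $\ve=e^{-|r|}$, for any set $\mathcal I$ of integers,
\begin{equation}\label{decay}
\Big\|\sum_{i\in\mathcal I}U_{s,i,r}\Big\|\ll e^{-|r|/2}[R_s].
\end{equation}
The frequencies $n$ of $U_{s,i,r}$ satisfy $(i+r)W_s\le\log|n|<(i+r+2)W_s$. Hence, for fixed $r$ and for $i$ of fixed parity, the partial sums of $\sum_iU_{s,i,r}$ are Fourier partial sums of a single function. The Carleson--Hunt inequality and \eqref{decay} give
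$$
\Big\|\max_{i_0}\Big|\sum_{i\le i_0}U_{s,i,r}\Big|\Big\|\ll e^{-|r|/2}[R_s].
$$
Summing over $r$, we control the partial sums that end at the end of a block. Any other partial sum differs from one of these by at most $(\sum_i\mathcal M_{B_{s,i}}^2)^{1/2}$. By Step 2, therefore,
\begin{equation}\label{range}
\|\mathcal M_{R_s}\|\ll[R_s].
\end{equation}

\smallskip
\emph{Step 4: the whole series.} Let
$$
V_s=\sum_{k\in R_s}c_kf(n_kx),\qquad V_s'=\sum_{|r|\le s}\sum_iU_{s,i,r}.
$$
By \eqref{decay},
$$
\sum_s\|V_s-V_s'\|\ll\sum_se^{-s/2}[R_s]\ll[\N].
$$
Since $sW_s=o(s2^s)$, the frequencies of $V_s'$ are of the form $\pm jn_k$ with $k\in R_s$ and $\log j\asymp s2^s$. As $(n_k)$ increases, there is an integer constant $K$ such that, for $s'\ge s+K$, all frequencies of $V'_{s'}$ exceed those of $V_s'$ in absolute value. Apply the Carleson--Hunt inequality in each residue class of $s$ modulo $K$, and then \eqref{glue} with $\ve=1$. Together with the preceding estimate, this gives
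$$
\Big\|\max_{s_0}\Big|\sum_{s\le s_0}V_s\Big|\Big\|\ll[\N].
$$
Every partial sum of the series differs from one of these sums by at most $(\sum_s\mathcal M_{R_s}^2)^{1/2}$. By \eqref{range}, we obtain \eqref{max1} and \eqref{max2}.

These inequalities extend to infinite sequences by monotone convergence. Applied to the tails of the series, they show that (a) implies (c) in both theorems.
\end{proof}

\begin{proof}[Proof of the optimality in Theorems~\ref{th1} and~\ref{th2}]
Suppose that (a) fails. Then we can choose $0=N_0<N_1<\cdots$, growing as fast as we please, with
$$
w(N_i)\le4^{-i}\Lambda_{N_i}\qquad(i\ge1).
$$
By Theorem~\ref{th3} and \eqref{slow}, and since $\lambda(L)\to0$, there is a constant $K$ such that, for each fixed $q\geq1$, we have $\Lambda_N\le K\Lambda_{\lfloor N/q\rfloor}$ for all large $N$.

In the first case, take $q_i=N_{i-1}+1$ and $\cN_i=\{1,\dots,\lfloor N_i/q_i\rfloor\}$. Then $q_i\cN_i\subset(N_{i-1},N_i]$.

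In the second case, take a set $\cN_i$ of $N_i-N_{i-1}$ integers with $\Lambda(\cN_i)\ge\frac12\Lambda_{N_i-N_{i-1}}$. Choose $q_i\ge i$ so large that $q_i\cN_i$ lies above all the earlier sets, and let $(n_k)$ be the increasing enumeration of $\bigcup q_i\cN_i$.

In both cases, if $(N_i)$ grows fast enough, then $\Lambda(\cN_i)\gg\Lambda_{N_i}$. Moreover, the elements of $q_i\cN_i$ occur in the series with indices $k\le N_i$. Let $a^{(i)}$ be a non-negative eigenvector for $\Lambda(\cN_i)$, normalized by
$$
\|a^{(i)}\|_2^2=\frac1{i^2w(N_i)}.
$$
Then $Q(a^{(i)},a^{(i)})\gg4^i/i^2\to\infty$. Lemma~\ref{diverge} provides $f\in C_\alpha$ and coefficients $c_k=b_{n_k}$ for which the series diverges in $L^2$ and almost everywhere. Since $w$ is non-decreasing,
$$
\sum_kc_k^2w(k)\le4\sum_iw(N_i)\|a^{(i)}\|_2^2=4\sum_ii^{-2}<\infty.
$$
Thus (b) and (c) both fail, and the proofs are complete.
\end{proof}

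\end{document}
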